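\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Zi}{{\cal Z}}
\newcommand{\Si}{{\cal S}}
\newcommand{\Ei}{{\cal E}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}

\title{An exact critical exponent for the random walk pinning model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the random walk pinning model, a random walk $X$ is rewarded for the time it spends at the position of a quenched random walk $Y$ with jump rate $\rho$. Disorder is known to shift the critical point in many cases, and the next question is which critical behavior it produces. We answer this question for walks on $\Z^d$ whose jump kernel decays like $|v|^{-d}(\log|v|)^{-1-\kappa}$, $\kappa>1$. The annealed transition is then of first order. We prove that for every $d\geq1$ and every $\rho>0$, the quenched free energy satisfies
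$$
F(\beta_c+u)=u^{\nu+o(1)},\qquad \nu=\tfrac12\big(1+\sqrt{4\kappa-3}\,\big).
$$
At $\beta_c$, the collision local time up to time $t$ is $t^{\nu/\kappa+o(1)}$, and the logarithm of the partition function has a Mittag-Leffler scaling limit. The proof carries out a strong disorder renormalization. Its main steps are a Liouville theorem for the limiting flow, and a convexity argument which reads off the exponent without any information on the value of $\beta_c$.
\end{abstract}

\section{Model and result}

Let $X$ and $Y$ be independent continuous time random walks on $\Z^d$, $d\geq 1$, started at the origin. They jump at rates $1$ and $\rho>0$, according to the same symmetric kernel $q$. In the {\it random walk pinning model} (RWPM) the path $Y$ is frozen, and the law $\mu_t$ of $(X_s)_{s\leq t}$ is replaced by
\begin{equation}\label{gibbs}
\frac{{\rm d}\mu^\beta_{t,Y}}{{\rm d}\mu_t}=\frac{e^{\beta L_t}}{Z^\beta_{t,Y}},\qquad
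L_t=\int_0^t1_{\{X_s=Y_s\}}\dd s,\qquad Z^\beta_{t,Y}=\E^X\big[e^{\beta L_t}\big],
\end{equation}
where $\beta\geq0$. The {\it quenched free energy} and the critical point are
\begin{equation}\label{Fdef}
F(\beta)=\lim_{t\to\infty}\frac1t\log Z^\beta_{t,Y},\qquad \beta_c=\sup\{\beta\geq 0:F(\beta)=0\}.
\end{equation}
Averaging $Z^\beta_{t,Y}$ over $Y$ before taking the logarithm gives the annealed free energy $F_{\rm ann}\geq F$, with critical point $\beta_c^{\rm ann}\leq\beta_c$.

Most work on the model asks whether disorder is {\it relevant}, in the sense that $\beta_c>\beta_c^{\rm ann}$. For walks with finite variance this holds in dimensions $d\geq4$ \cite{BGdH11,BS10}, and in the marginal dimension $d=3$ by Birkner and Sun \cite{BS11} and Berger and Toninelli \cite{BT10}. For kernels on $\Z$ that decay like $|v|^{-1-\gamma}$, Berger and Lacoin \cite{BL25a,BL25b} recently proved a shift for every $\rho$ when $\gamma\leq 2/3$, and no shift for small $\rho$ when $2/3<\gamma<1$.

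Behind these results lies the expectation that relevant disorder drives the system to a new fixed point, with new critical exponents. On this, the literature offers bounds. For simple random walks in $d\geq3$, one has $F(\beta_c+u)\leq Cu^2$ \cite{BL11}, as for the {\it random pinning model} (RPM) with i.i.d.\ charges \cite{GT06}. For the RPM with excursion weights $e^{-n^\zeta}$, Lacoin \cite{L17} showed that the transition stays of first order if $\zeta>1/2$. For $\zeta<1/2$ and Gaussian charges he showed that the exponent, if it exists, lies between $2(1-\zeta)$ and $(1-\zeta)/\zeta$. For polynomial excursion weights, a transition of infinite order is predicted \cite{TC01,DR14}, and this has been proved for recursive toy models on trees \cite{CDDHLS21,HMP20}. Exact exponents are known in some models whose quenched critical point is explicit, such as \cite{BL12,GL18}.

Here we identify the disordered fixed point, and its exponents, for a class of RWPMs in which the critical point is shifted and not explicit. With $|\cdot|$ the maximum norm, define the {\it height} of a vector $v\in\Z^d$ and the tail of the height of a jump by
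$$
h(v)=d\log(1+|v|),\qquad Q(x)=q(\{v:h(v)>x\}).
$$
We assume that $q(v)>0$ for $v\neq0$ and that, for some $\kappa>1$,
\begin{equation}\label{ass}
\lim_{|v|\to\infty}\frac{-\log q(v)}{h(v)}=1,\qquad\qquad \lim_{x\to\infty}\frac{Q(rx)}{Q(x)}=r^{-\kappa}\quad\mbox{for all }r>0.
\end{equation}
The basic example is $q(v)\propto(1+|v|)^{-d}(\log(2+|v|))^{-1-\kappa}$. For $d=1$ this is the endpoint $\gamma=0$ of the family studied in \cite{BL25a,BL25b}. The condition $\kappa>1$ makes the mean height of a jump finite.

Let $p_t$ be the transition kernel of $X$. For each $\gamma\in(0,1)$ we have $q(v)\geq c_\gamma|v|^{-d-\gamma}$, so Fourier inversion shows that $p_t(0)$ decays faster than any power of $t$. The annealed model is solved by the equation $\beta\int_0^\infty e^{-tF_{\rm ann}(\beta)}p_{(1+\rho)t}(0)\dd t=1$. Hence $\beta_c^{\rm ann}=(1+\rho)/\int_0^\infty p_t(0)\dd t>0$, and $F_{\rm ann}$ vanishes linearly at $\beta_c^{\rm ann}$. Disorder changes this as follows.

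\begin{teo}{\bf [Quenched critical exponent]}\label{T:exp}\\
Assume (\ref{ass}). For every $d\geq1$ and $\rho>0$, we have $0<\beta_c<\infty$ and
\begin{equation}\label{nu}
\lim_{u\downarrow0}\frac{\log F(\beta_c+u)}{\log u}=\nu:=\frac{1+\sqrt{4\kappa-3}}{2}.
\end{equation}
\end{teo}
{\bf Remark.} The exponent depends on $d$, $\rho$ and $q$ only through $\kappa$, and it takes every value in $(1,\infty)$. For $\kappa=2$ it is the golden ratio. By convexity of $F$, the contact fraction, given by the one-sided derivatives of $F$, is $u^{\nu-1+o(1)}$ at $\beta_c+u$. So the transition is always continuous. But $\nu<2$ when $\kappa<3$, so the quadratic bound of \cite{BL11} does not extend to all transient walks. We know of no earlier pinning model on the line with a shifted, non-explicit critical point for which an exponent $\nu\in(1,\infty)$ has been determined.
\medskip

We also describe the model at $\beta_c$. Choose $b_t$ with $\rho\, t\,Q(b_t)\to1$, so that $b_t=t^{1/\kappa+o(1)}$. Let $S$ be the positive stable variable with $\E[e^{-\lambda S}]=e^{-\lambda^{1/\kappa}}$.

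\begin{teo}{\bf [The model at its critical point]}\label{T:crit}\\
Assume (\ref{ass}), and let $d\geq 1$ and $\rho>0$.
\begin{itemize}
\item[(i)] There is a constant $c_\kappa\in(0,\infty)$, depending only on $\kappa$, such that $b_t^{-1}\log Z^{\beta_c}_{t,Y}$ converges in law to $c_\kappa S^{-1/\kappa}$ as $t\to\infty$.
\item[(ii)] For every $\eps>0$, $\mu^{\beta_c}_{t,Y}\big(t^{\nu/\kappa-\eps}\leq L_t\leq t^{\nu/\kappa+\eps}\big)\to1$ in probability as $t\to\infty$.
\item[(iii)] $\beta_c>\beta_c^{\rm ann}$.
\end{itemize}
\end{teo}
{\bf Remark.} The theorems do not cover walks with finite variance, or with $\gamma>0$. Formally these correspond to $\kappa=\infty$. The divergence $\nu\sim\sqrt\kappa$ agrees with the prediction of an infinite order transition for them, but does not prove it.
\medskip

The mechanism is the following. To follow a jump of $Y$ of height $x$, the walk $X$ must hit one site among roughly $e^x$, which costs about $x$ in $\log Z$. Passing several jumps in a single excursion costs only the largest of their heights. We therefore cut time into blocks at the jumps higher than $x$. A block is worth a visit if its log partition function exceeds $x$. When $x$ is raised, neighboring blocks merge, their excesses add up, and the rising entry cost is subtracted. Thermal corrections are $o(x)$ in each such step, although they accumulate and affect $\beta_c$.

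This is a strong disorder renormalization in the spirit of \cite{F95,TC01,DR14}. The limiting flow is the continuous time Derrida--Retaux equation of Hu, Mallein and Pain \cite{HMP20}, with the constant branching rate replaced by $\kappa/x$. Related equations with varying rates appear in \cite{LS20}. It was discovered in \cite{HMP20} that mixtures of an atom at $0$ and an exponential law are preserved by the equation, which then reduces to a planar differential equation, and we use this reduction. What is new here is the derivation of the flow from the RWPM at a fixed temperature, the proof that {\it every} scaling limit belongs to the solvable family, and the passage from the limit back to the critical exponent.
\medskip

{\bf Outline.} Section~\ref{S:rep} introduces a subadditive partition function. Section~\ref{S:cg} sets up the coarse graining, states two key propositions, and deduces Theorem~\ref{T:exp} from them. Theorem~\ref{T:crit} is deduced in Section~\ref{S:crit}. The two propositions are proved in Sections~\ref{S:fv} and~\ref{S:lim}. Appendix~\ref{S:RW} contains the random walk estimates, and Appendix~\ref{S:ode} the analysis of the planar equation.
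\medskip

{\bf Notation:} $\P$ and $\E$ refer to the disorder and to auxiliary randomness. Constants $C$ may depend on $d$, $q$ and $\rho$. We write $\preceq$ for stochastic domination, and $o_\P(x)$ for a random variable whose ratio to $x$ tends to $0$ in probability. We put
\begin{equation}\label{omega}
\omega=\nu-1>0,\qquad\mbox{so that}\qquad \omega^2+\omega=\kappa-1 .
\end{equation}
For the theorems of Potter and Karamata on regular variation, see \cite[Sec.~1.5]{BGT87}.

\section{Representation as a weighted renewal process with free ends}\label{S:rep}

Set $K_Y(s,t)=p_{t-s}(Y_t-Y_s)\leq1$. Expanding the exponential as in \cite{BS10,BS11} gives
\begin{equation}\label{Zexp}
Z^\beta_{t,Y}=1+\sum_{k\geq1}\beta^k\int_{0=\sigma_0<\sigma_1<\dots<\sigma_k<t}\ \prod_{i=1}^kK_Y(\sigma_{i-1},\sigma_i)\dd\sigma_1\cdots{\rm d}\sigma_k .
\end{equation}
For a bounded interval $I=[s,t)$ we use the variant in which the first contact is free:
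\begin{equation}\label{Vdef}
\Zi(I)=\sum_{k\geq1}\beta^k\int_{s<\sigma_1<\dots<\sigma_k<t}\ \prod_{i=2}^kK_Y(\sigma_{i-1},\sigma_i)\dd\sigma_1\cdots{\rm d}\sigma_k,\qquad V(I)=\log(1+\Zi(I)).
\end{equation}
The quantity $V(I)$ depends only on the increments of $Y$ inside $I$, and it increases with $I$. It is a non-decreasing convex function of $\log\beta$, because $1+\Zi(I)$ is a power series in $\beta$ with non-negative coefficients. Since $K_Y\leq1$, for adjacent intervals $I,I'$ we have
\begin{equation}\label{sub}
0\leq V(I)\leq\beta|I|,\qquad V(I\cup I')\leq V(I)+V(I'),\qquad \log Z^\beta_{t,Y}\leq V([0,t)).
\end{equation}
Let $I^\circ$ be $I$ with its first unit of time removed. Then $V(I^\circ)\geq V(I)-\beta$, and therefore
\begin{equation}\label{trim}
\log\Zi(I^\circ)\geq V(I)-\beta-1\qquad\mbox{whenever } V(I)\geq\beta+1 .
\end{equation}

Let $J(s,t)$ be the number of jumps of $Y$ in $(s,t]$, and $H(s,t)$ the largest of their heights ($0$ if there is none). The next lemma is proved in Appendix~\ref{S:RW}.

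\begin{lem}{\bf [Cost of an excursion]}\label{L:K}
For each $\eps\in(0,1]$ there is $C_\eps$ such that for all $s<t$,
\begin{equation}\label{Kup}
\log K_Y(s,t)\leq-(1-\eps)\,h(Y_t-Y_s)+C_\eps\log(2+t-s),
\end{equation}
and, if $t-s\geq1$, for all $x\geq0$,
\begin{equation}\label{Klow}
-\log K_Y(s,t)\leq(1+\eps)\max\{x,H(s,t)\}+(t-s)Q(x)+C_\eps\log\big(2+t-s+J(s,t)\big).
\end{equation}
\end{lem}

\begin{lem}{\bf [Free energy]}\label{L:F}
Almost surely, $t^{-1}\log Z^\beta_{t,Y}$ and $t^{-1}V([0,t))$ converge to the same constant $F(\beta)$. Moreover $0<\beta_c<\infty$ and $F(\beta_c)=0$.
\end{lem}
{\bf Proof.} By (\ref{sub}) and Kingman's theorem, $t^{-1}V([0,t))$ converges a.s.\ to a constant $F(\beta)$. If $F(\beta)=0$, the first claim follows from (\ref{sub}) and $Z^\beta_{t,Y}\geq1$. Otherwise we use (\ref{sub}), (\ref{trim}) and
$$
Z^\beta_{t,Y}\geq\Zi([1,t))\inf_{1\leq s\leq t}K_Y(0,s).
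$$
Heights have finite mean, so $H(0,t)=o(t)$ a.s. Thus (\ref{Klow}) with $x=\sqrt t$ shows that the infimum is $e^{-o(t)}$.

Next, force $X=Y$ at all integer times, and forbid $X$ to jump in the unit intervals in which $Y$ does not jump. This gives $F(\beta)\geq e^{-\rho}(\beta-1)+\E[\log K_Y(0,1)]$, and the last term is finite by (\ref{Klow}). So $\beta_c<\infty$. Also $\beta_c\geq\beta_c^{\rm ann}>0$ by Jensen's inequality. Finally, $F$ is convex and finite, so $F(\beta_c)=0$.
\qed

\section{Coarse graining and the renormalization flow}\label{S:cg}

From now on $\beta\in[0,\bar\beta]$, where $\bar\beta=2\beta_c$. Let $T_x$ be the time of the first jump of $Y$ with height larger than $x$. It is exponential with rate $\rho Q(x)$. We call $[0,T_x)$ a {\it block of level $x$}, and define
$$
V_x=V([0,T_x)),\qquad D_x=(V_x-x)_+,\qquad M(\beta,x)=\E[D_x]/x .
$$
Thus $M$ is the mean gain from visiting a block, in units of the entry cost. It is continuous in $\beta$, vanishes at $\beta=0$, and is non-decreasing and convex in $\log\beta$. The first key proposition relates $M$ to the free energy. Note that $xQ(x)=x^{1-\kappa+o(1)}\to0$.

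\begin{prop}{\bf [Finite volume criterion]}\label{P:fv}
There are $C_0$ and $x_0$ such that
\begin{equation}\label{fv}
\Big|\frac{F(\beta)}{\rho\,xQ(x)}-M(\beta,x)\Big|\leq C_0\qquad\mbox{for all } x\geq x_0\mbox{ and }\beta\in[0,\bar\beta].
\end{equation}
\end{prop}

The second key proposition describes how blocks evolve with the level. For Theorem~\ref{T:crit} we also need blocks that are stopped by a clock. For $\ell\geq0$, let $\Ei_\ell$ be an independent exponential time with rate $\ell$, where $\Ei_0=\infty$. Put
$$
T_{x,\ell}=T_x\wedge\Ei_\ell,\qquad D_{x,\ell}=\big(V([0,T_{x,\ell}))-x\big)_+,\qquad U_{x,\ell}=\log Z^\beta_{T_{x,\ell},Y}.
$$
Theorem~\ref{T:exp} uses only $\ell=0$, which is the case $\lambda=0$ below.

\begin{prop}{\bf [Scaling limit]}\label{P:lim}
Let $\beta_n\in[0,\bar\beta]$ and $x_n\to\infty$ satisfy $\sup_nM(\beta_n,x_n)<\infty$. Fix $\lambda\geq0$, and set
$$
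\ell_n=\lambda\rho Q(x_n),\qquad a(r)=\frac{\kappa}{r(1+\lambda r^\kappa)} .
$$
Then there are a subsequence, a constant $C_1$, and continuous functions $m,g:(0,\infty)\to[0,\infty)$ with the following properties, where all block variables are taken at $\beta=\beta_n$.
\begin{itemize}
\item[(a)] $\limsup_n x_n^{-2}\,\E[V_{rx_n}^2]\leq C_1^2r^2$ for $r\leq1$.
\item[(b)] For every $r>0$, we have $x_n^{-1}\E[D_{rx_n,\ell_n}]\to m(r)$, and $x_n^{-1}U_{rx_n,\ell_n}$ converges in law to an exponential variable with mean $g(r)$ (to $0$ if $g(r)=0$).
\item[(c)] $g(r)=\int_0^ra(s)m(s)\dd s$. Either $m\equiv0$, or $m>0$ everywhere and $m'=am-m/g$.
\end{itemize}
\end{prop}

Suppose $m>0$, and let $A(\tau)=e^{-\tau}m(e^\tau)$ and $B(\tau)=e^{-\tau}g(e^\tau)$. By (a)--(c), these functions are bounded as $\tau\to-\infty$, and they solve
\begin{equation}\label{ode}
\dot A=A\Big(\kappa_\lambda(\tau)-1-\frac1B\Big),\qquad \dot B=\kappa_\lambda(\tau)A-B,\qquad\mbox{with }\ \kappa_\lambda(\tau)=\frac{\kappa}{1+\lambda e^{\kappa\tau}} .
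\end{equation}
For $\lambda=0$ the system is autonomous. Its only equilibrium in $(0,\infty)^2$, and the Jacobian there, are
\begin{equation}\label{jac}
A_*=\frac1{\kappa(\kappa-1)},\qquad B_*=\frac1{\kappa-1},\qquad {\cal J}=\begin{pmatrix}0&(\kappa-1)/\kappa\\ \kappa&-1\end{pmatrix}.
\end{equation}
By (\ref{omega}), the eigenvalues of ${\cal J}$ are $\omega$ and $-1-\omega$. This is where the square root in (\ref{nu}) comes from. The following lemma is proved in Appendix~\ref{S:ode}.

\begin{lem}{\bf [Solutions of the planar system]}\label{L:ode}
\begin{itemize}
\item[(i)] There is an increasing homeomorphism $\Phi:[-\infty,\infty)\to[0,\infty)$, with $\Phi(\theta)=A_*+\theta+o(\theta)$ as $\theta\to0$, such that the following holds. If $\lambda=0$, then every positive solution of (\ref{ode}) on $\R$ which is bounded as $\tau\to-\infty$ satisfies $A(\tau)=\Phi(\theta e^{\omega\tau})$ for some $\theta\in\R$.
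\item[(ii)] For each $\lambda>0$, at most one positive solution on $\R$ satisfies $(A,B)=(A_*,B_*)+O(e^{\kappa\tau/2})$ as $\tau\to-\infty$.
\end{itemize}
\end{lem}

\begin{cor}\label{C:flow}
Let $\beta_n\in[0,\bar\beta]$ and $x_n\to\infty$. If $M(\beta_n,x_n)\to\Phi(\theta)$ for some $\theta\in[-\infty,\infty)$, then $M(\beta_n,rx_n)\to\Phi(r^\omega\theta)$ for every $r>0$.
\end{cor}
{\bf Proof.} By Prop.~\ref{P:lim} and Lemma~\ref{L:ode}, every subsequence has a further subsequence along which $M(\beta_n,rx_n)\to\Phi(r^\omega\theta')$ for all $r$. Here $\theta'=-\infty$ corresponds to $m\equiv0$. Taking $r=1$ shows that $\theta'=\theta$.
\qed

Corollary~\ref{C:flow} comes with no rate. It does not say how a perturbation of $\beta_c$ grows while its effect on $M$ is still $o(1)$, and this is the case over most of the relevant scales. We get around this by using convexity on both sides of $\beta_c$.
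\bigskip

\noindent{\bf Proof of Theorem \ref{T:exp}.} {\it Step 1: the critical system converges to the equilibrium.} We show that
\begin{equation}\label{Mcrit}
\lim_{x\to\infty}M(\beta_c,x)=A_* .
\end{equation}
Fix $\delta\in(0,A_*)$. There is $x_\delta$ such that for $x\geq x_\delta$ and $\beta\in[0,\bar\beta]$,
\begin{equation}\label{trap}
M(\beta,x)<A_*-\delta\quad\Longrightarrow\quad M(\beta,2x)<A_*-\delta .
\end{equation}
Otherwise Corollary~\ref{C:flow} would yield $\theta\in[-\infty,0)$ with $\Phi(\theta)\leq A_*-\delta\leq\Phi(2^\omega\theta)$, which is impossible.

Suppose that $M(\beta_c,x)<A_*-\delta$ for some $x\geq x_\delta$. By continuity, the same holds for some $\beta\in(\beta_c,\bar\beta]$. By (\ref{trap}), $M(\beta,2^kx)$ is then bounded in $k$, and (\ref{fv}) gives $F(\beta)=0$. This contradicts $\beta>\beta_c$. Hence $\liminf_xM(\beta_c,x)\geq A_*$.

Since $F(\beta_c)=0$, (\ref{fv}) shows that $\limsup_xM(\beta_c,x)$ is finite. Write it as $\Phi(\theta)$, with $\theta\geq0$. Corollary~\ref{C:flow} gives $\Phi(2^\omega\theta)\leq\Phi(\theta)$, so $\theta=0$. This proves (\ref{Mcrit}).
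\medskip

{\it Step 2: the width of the critical window.} Let $M_x(u)=M(\beta_ce^u,x)$. This function of $u$ is convex, non-decreasing and tends to $0$ at $-\infty$, so it is strictly increasing where it is positive. For fixed $u\in(0,\log2]$, (\ref{fv}) gives $M_x(u)\to\infty$ as $x\to\infty$. Thus for $\delta\in(0,A_*)$ and large $x$ there are unique $u_\pm(x)>0$ with
$$
M_x(\pm u_\pm(x))=A_*\pm\delta ,
$$
and $u_+(x)\to0$. Define $\theta_\pm$ and $\alpha_\pm\in(0,1)$ by
$$
\Phi(\theta_\pm)=A_*\pm\delta,\qquad \Phi(2^{-\omega}\theta_\pm)=A_*\pm\alpha_\pm\delta .
$$
Since $\Phi'(0)=1$, we have $\alpha_\pm\to2^{-\omega}$ as $\delta\downarrow0$.

By Corollary~\ref{C:flow}, $M_{x/2}(\pm u_\pm(x))\to A_*\pm\alpha_\pm\delta$ as $x\to\infty$. In particular the ratios $\varrho_\pm(x)=u_\pm(x)/u_\pm(x/2)$ are smaller than $1$ for large $x$. Convexity of $M_{x/2}$ between $0$ and $\pm u_\pm(x/2)$, together with (\ref{Mcrit}), gives
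$$
A_*\pm\alpha_\pm\delta\ \leq\ A_*\pm\varrho_\pm(x)\,\delta+o(1).
$$
The two signs give bounds in opposite directions:
$$
\liminf_{x\to\infty}\varrho_+(x)\geq\alpha_+,\qquad\limsup_{x\to\infty}\varrho_-(x)\leq\alpha_- .
$$
To link them, use convexity of $M_x$ between $-u_-(x)$ and $u_+(x)$:
$$
A_*+o(1)=M_x(0)\leq A_*+\delta\,\frac{u_-(x)-u_+(x)}{u_-(x)+u_+(x)} .
$$
So $u_+(x)\leq2u_-(x)$ for large $x$. Given $\eps\in(0,\omega/2)$, we can therefore fix $\delta$ so small that for all large $k$,
\begin{equation}\label{window}
2^{-k(\omega+\eps)}\leq u_+(2^k)\leq2u_-(2^k)\leq2\cdot2^{-k(\omega-\eps)} .
\end{equation}

{\it Step 3: the free energy.} At $\beta=\beta_ce^{u_+(x)}$, (\ref{fv}) gives $F(\beta)\leq CxQ(x)$. Fix $r$ with $\Phi(r^\omega\theta_+)>C_0+1$. By Corollary~\ref{C:flow} and (\ref{fv}) at level $rx$, we also have $F(\beta)\geq\rho\,rxQ(rx)$ for large $x$. Hence
$$
F\big(\beta_ce^{u_+(2^k)}\big)=2^{-k(\kappa-1+o(1))}.
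$$
The sequence $u_+(2^k)$ eventually decreases to $0$, and $F$ is monotone. By (\ref{window}), every limit point of $\log F(\beta_ce^u)/\log u$ as $u\downarrow0$ therefore lies in $[\frac{\kappa-1}{\omega+\eps},\frac{\kappa-1}{\omega-\eps}]$. Let $\eps\downarrow0$. Since $(\kappa-1)/\omega=\nu$ and $\beta_ce^u-\beta_c\sim\beta_cu$, this proves (\ref{nu}).
\qed

\section{Proof of Theorem \ref{T:crit}}\label{S:crit}

{\bf Proof of (i).} Apply Prop.~\ref{P:lim} with $\beta_n=\beta_c$, with $\lambda>0$, and with any $x_n\to\infty$. We have $D_{rx_n,\ell_n}\leq D_{rx_n}$, with equality unless $\Ei_{\ell_n}<T_{rx_n}$. Moreover,
\begin{equation}\label{ring}
\P(\Ei_{\ell_n}<T_{rx_n})\to\frac{\lambda r^\kappa}{1+\lambda r^\kappa}.
\end{equation}
By (\ref{Mcrit}), property (a) and the Cauchy--Schwarz inequality, every limit $m$ satisfies $m(r)\leq A_*r$ for all $r$, and $m(r)=A_*r(1+O(r^{\kappa/2}))$ as $r\downarrow0$. By (c), also $g(r)=B_*r(1+O(r^{\kappa/2}))$.

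Lemma~\ref{L:ode}(ii) now shows that $g=g_\lambda$ depends only on $\kappa$ and $\lambda$, so that no subsequence is needed. Changing $\lambda$ in (\ref{ode}) amounts to a shift of $\tau$, and hence $g_\lambda(r)=\lambda^{-1/\kappa}g_1(\lambda^{1/\kappa}r)$. Define
$$
c_\kappa=\lim_{r\to\infty}g_1(r).
$$
This is positive. It is finite because $a(r)m(r)\leq\kappa A_*/(1+r^\kappa)$ for $\lambda=1$, and $\kappa>1$.

Let $r\to\infty$ in (b) and (\ref{ring}). We find that $x_n^{-1}\log Z^{\beta_c}_{\Ei_{\ell_n},Y}$ converges in law to an exponential variable with mean $c_\kappa\lambda^{-1/\kappa}$. For $y>0$, let $\sigma_n=\inf\{t:\log Z^{\beta_c}_{t,Y}>yx_n\}$. Since $Z^{\beta_c}_{t,Y}$ is continuous and non-decreasing in $t$,
$$
\E\big[e^{-\lambda\rho Q(x_n)\sigma_n}\big]=\P(\sigma_n<\Ei_{\ell_n})\to\exp\big(-y\lambda^{1/\kappa}/c_\kappa\big)\qquad\mbox{for all }\lambda>0 .
$$
So $\rho Q(x_n)\sigma_n$ converges in law to $(y/c_\kappa)^\kappa S$. Taking $x_n=b_{t_n}$ for any $t_n\to\infty$ gives
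$$
\P\big(\log Z^{\beta_c}_{t_n,Y}>yb_{t_n}\big)=\P(\sigma_n<t_n)\to\P\big(c_\kappa S^{-1/\kappa}>y\big),
$$
which is (i).
\qed

\noindent{\bf Proof of (ii).} Take $\eps$ and $\delta$ as in (\ref{window}). Let $x=2^k$, where $2^k\leq b_t<2^{k+1}$, and set
$$
\beta_+=\beta_c\exp(x^{-\omega-\eps}),\qquad\beta_-=\beta_c\exp(-x^{-\omega+2\eps}).
$$
By (\ref{window}), $M(\beta_+,x)\leq A_*+\delta$ for large $k$. For each fixed $i$ and large $k$, (\ref{window}) also gives $x^{-\omega+2\eps}\geq u_-(2^{k-i})$. Hence $\limsup M(\beta_-,x)\leq\Phi(2^{i\omega}\theta_-)$ by Corollary~\ref{C:flow}. Letting $i\to\infty$, we get $M(\beta_-,x)\to0$.

Apply Prop.~\ref{P:lim} with $\lambda=0$. For every $r$, it shows that $x^{-1}\log Z^{\beta_+}_{T_{rx},Y}$ is tight and that $x^{-1}\log Z^{\beta_-}_{T_{rx},Y}\to0$ in probability. Since $\limsup_t\P(T_{rx}<t)\leq(2/r)^\kappa$, the same two statements hold with $t$ in place of $T_{rx}$. By (i), $x/\log Z^{\beta_c}_{t,Y}$ is tight as well. Markov's inequality gives
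$$
\mu^{\beta_c}_{t,Y}(L_t\geq y)\leq e^{-(\beta_+-\beta_c)y}Z^{\beta_+}_{t,Y},\qquad
\mu^{\beta_c}_{t,Y}(L_t\leq y)\leq e^{(\beta_c-\beta_-)y}\,Z^{\beta_-}_{t,Y}\big/Z^{\beta_c}_{t,Y}.
$$
The first bound tends to $0$ in probability for $y=x^{\nu+2\eps}$, and the second does so for $y=x^{\nu-3\eps}$. As $x=t^{1/\kappa+o(1)}$ and $\eps$ is arbitrarily small, (ii) follows.
\qed

\noindent{\bf Proof of (iii).} We have $\E[K_Y(s,t)]=p_{(1+\rho)(t-s)}(0)$, and $\beta_c^{\rm ann}p_{(1+\rho)t}(0)$ is a probability density in $t$. By (\ref{Zexp}), at $\beta=\beta_c^{\rm ann}$ the mean $\E[Z^\beta_{t,Y}]$ is the renewal function of this density, so it is $O(t)$. By (i), the same cannot be true at $\beta_c$. Hence $\beta_c\neq\beta_c^{\rm ann}$, and so $\beta_c>\beta_c^{\rm ann}$.
\qed

\section{Proof of Proposition \ref{P:fv}}\label{S:fv}

Cut $[0,\infty)$ at the jumps of height larger than $x$. This produces i.i.d.\ blocks $I_1,I_2,\dots$ with mean length $1/(\rho Q(x))$. By (\ref{sub}), Lemma~\ref{L:F} and the law of large numbers,
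$$
F(\beta)\leq\rho Q(x)\,\E[V_x]\leq\rho\,xQ(x)\big(M(\beta,x)+1\big).
$$

For the lower bound, assume $x\geq\bar\beta+1$. Let $h_j>x$ be the height of the jump that ends $I_j$, and let $J_j$ be the number of jumps inside $I_j$. With $C_1$ the constant of Lemma~\ref{L:K} for $\eps=1$, put
$$
R_j=2h_j+|I_j|\,Q(x)+C_1\log(3+|I_j|+J_j).
$$
If $j<j'$, $\sigma\in I_j$ and $\sigma'\in I_{j'}^\circ$, then $\sigma'-\sigma\geq1$, and (\ref{Klow}) gives
$$
-\log K_Y(\sigma,\sigma')\leq R_j+R_{j+1}+\dots+R_{j'} .
$$
Let $\Si=\{j\leq k:V(I_j)>x\}$. In $\Zi(I_1\cup\dots\cup I_k)$, keep only the configurations that have a contact in $I_j^\circ$ for each $j\in\Si$ and no contact outside these intervals. Each $R_j$ is charged to at most two excursions between blocks. Using (\ref{trim}) and $x\geq\beta+1$, we obtain
$$
V(I_1\cup\dots\cup I_k)\geq\sum_{j\leq k}\big(V(I_j)-x\big)_+-2\sum_{j\leq k}R_j .
$$
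This is trivially true also when $\Si=\emptyset$.

By Karamata's theorem, $\E[h_1]\sim\frac{\kappa}{\kappa-1}x$. Also $\E|I_1|\,Q(x)=1/\rho$, and by Jensen's inequality the last term of $R_1$ has mean $O(\log x)$. So $\E[R_1]\leq Cx$ for large $x$. The law of large numbers now gives $F(\beta)\geq\rho\,xQ(x)(M(\beta,x)-2C)$.
\qed

\section{Proof of Proposition \ref{P:lim}}\label{S:lim}

Throughout this section $\beta=\beta_n$, and constants may also depend on $\lambda$ and on $\sup_nM(\beta_n,x_n)$.

We use the following decomposition. Let $x<x'$ and $\ell\geq0$. The jumps with heights in $(x,x']$ cut $I=[0,T_{x',\ell})$ into pieces $I_1,\dots,I_N$. By the marking theorem for Poisson processes, $N$ is geometric on $\{1,2,\dots\}$ with
\begin{equation}\label{geom}
\P(N=1)=\frac{\rho Q(x')+\ell}{\rho Q(x)+\ell}.
\end{equation}
Given $N$, the pieces, with the increments of $Y$ inside them, are i.i.d.\ copies of $[0,T_{x,\ell})$. The $N-1$ separating jumps are i.i.d.\ and independent of the pieces.

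\begin{lem}{\bf [Moment bound]}\label{L:mom}
Fix an integer $k>\kappa$. Then $\limsup_nx_n^{-k}\,\E[V_{rx_n}^k]$ is finite for every $r>0$, and it is at most $Cr^k$ for $r\leq1$.
\end{lem}
{\bf Proof.} By (\ref{fv}), $F(\beta_n)\leq Cx_nQ(x_n)$. By Potter's bounds, there is $x_*$ such that $x_nQ(x_n)\leq2xQ(x)$ for $x_*\leq x\leq x_n$. Using (\ref{fv}) at level $x$, we get
\begin{equation}\label{mean}
\E[V_x]\leq Cx\qquad\mbox{for }x_*\leq x\leq x_n .
\end{equation}
Take $\ell=0$ and $x'=rx$ with $r>1$. By (\ref{sub}), $V_{rx}\leq\sum_{j\leq N}V(I_j)$. Rosenthal's inequality for non-negative variables \cite{R70}, applied given $N$, yields
\begin{equation}\label{ros}
\E[V_{rx}^k]\leq C_k\big(\E[N]\,\E[V_x^k]+\E[N^k]\,\E[V_x]^k\big),
\end{equation}
where $C_k$ depends only on $k$. Fix $r_0>1$ with $2C_kr_0^{\kappa-k}\leq\frac12$. Enlarge $x_*$ so that $\E[N]=Q(x)/Q(r_0x)\leq2r_0^\kappa$ for $x\geq x_*$. Then $f(x)=x^{-k}\E[V_x^k]$ satisfies
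$$
f(r_0x)\leq\tfrac12f(x)+C\qquad\mbox{for }x_*\leq x\leq x_n .
$$
On $[x_*,r_0x_*]$ the function $f$ is bounded uniformly in $n$, because $V_x\leq\bar\beta T_x$. By iteration, $f\leq C$ on $[x_*,x_n]$. For $r>1$, apply (\ref{ros}) once more with $x=x_n$.
\qed

Since $k\geq2$, this proves (a). The variables $D_{x,\ell}$ and $U_{x,\ell}$ are at most $V_x$, so the bound applies to them too.

\begin{lem}{\bf [One renormalization step]}\label{L:step}
Fix $0<s<r$. In the decomposition above take $x=sx_n$, $x'=rx_n$ and $\ell=\ell_n$. Let $D^{(j)}=(V(I_j)-x)_+$, and let $U^{(1)}=U_{x,\ell}$ be the log partition function of the first piece. Then, up to errors $o_\P(x_n)$,
\begin{align}
\Big(\sum_{j=1}^ND^{(j)}-N(x'-x)\Big)_+\ &\leq\ D_{x',\ell}\ \leq\ \Big(\sum_{j=1}^ND^{(j)}-(x'-x)\Big)_+,\label{stepD}\\
U^{(1)}+\sum_{j=2}^ND^{(j)}-(N-1)(x'-x)\ &\leq\ U_{x',\ell}\ \leq\ U^{(1)}+\sum_{j=2}^ND^{(j)} .\label{stepU}
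\end{align}
\end{lem}
{\bf Proof.} The variables $N$, $|I|\,Q(x_n)$ and $J\,Q(x_n)$ are tight, where $J$ is the number of jumps inside $I$. In particular $\log(2+|I|+J)/\log x_n$ is tight. We claim that there is a non-negative $\Delta=o_\P(x_n)$ such that, for $\sigma<\sigma'$ in $I$,
\begin{align}
K_Y(\sigma,\sigma')&\geq e^{-x'-\Delta}&&\mbox{if }\sigma'-\sigma\geq1,\label{cl1}\\
K_Y(\sigma,\sigma')&\leq e^{-x+\Delta}&&\mbox{if $\sigma$ and $\sigma'$ lie in different pieces.}\label{cl2}
\end{align}
The bound (\ref{cl1}) follows from (\ref{Klow}) at level $x'$, since all jumps inside $I$ have height at most $x'$ and $\eps$ is arbitrary.

For (\ref{cl2}) we must exclude cancellations between jumps. By (\ref{ass}), the height of a separating jump, divided by $x_n$, converges in law to a distribution without atoms. So with probability tending to $1$, the heights of the separating jumps differ from each other, and from $x$, by more than $\sqrt{x_n}$, and moreover $J\leq\exp(x_n^{1/3})$. On this event, let $\sigma$ and $\sigma'$ lie in different pieces, and let $v$ be the largest jump between them. Then $h(v)>x$, and the other jumps between them have total norm at most $J(1+|v|)e^{-\sqrt{x_n}/d}\leq|v|/2$ for large $n$. Hence $h(Y_{\sigma'}-Y_\sigma)\geq x-d\log2$, and (\ref{Kup}) gives (\ref{cl2}).

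Now group the configurations in (\ref{Vdef}) and (\ref{Zexp}) according to the set $\Si$ of pieces that they visit. By (\ref{cl2}),
\begin{gather*}
e^{V(I)}\leq1+\sum_{\Si\neq\emptyset}e^{(|\Si|-1)(\Delta-x)}\prod_{j\in\Si}\Zi(I_j)\leq2^N\exp\Big(x+N\Delta+\sum_{j=1}^ND^{(j)}\Big),\\
e^{U_{x',\ell}}\leq e^{U^{(1)}}\prod_{j=2}^N\big(1+e^{\Delta-x}\Zi(I_j)\big)\leq2^N\exp\Big(U^{(1)}+N\Delta+\sum_{j=2}^ND^{(j)}\Big).
\end{gather*}
These are the two upper bounds.

For the lower bounds take $\Si=\{j:V(I_j)>x\}$, and keep the configurations that visit exactly the intervals $I_j^\circ$ with $j\in\Si$. If $\Si=\emptyset$, the lower bound in (\ref{stepD}) is trivial. Otherwise (\ref{trim}) and (\ref{cl1}) give, for large $n$,
$$
V(I)\geq\sum_{j\in\Si}\big(D^{(j)}+x-\bar\beta-1\big)-(|\Si|-1)(x'+\Delta).
$$
Subtracting $x'$ proves the lower bound in (\ref{stepD}). For (\ref{stepU}), we allow all configurations in the first piece and restrict the others in the same way. This gives
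$$
U_{x',\ell}\geq U^{(1)}+\sum_{j\in\Si,\,j\geq2}\big(D^{(j)}+x-\bar\beta-1-x'-\Delta\big),
$$
and the lemma follows.
\qed

\noindent{\bf Proof of Prop.~\ref{P:lim}.} {\it Step 1: extraction of a limit.} By Lemma~\ref{L:mom}, we can pass to a subsequence along which, for every rational $r>0$, the variables $D_{rx_n,\ell_n}/x_n$ and $U_{rx_n,\ell_n}/x_n$ converge in law. Call the limits $\xi_r$ and $\zeta_r$. By (\ref{geom}) and Lemma~\ref{L:step}, for $s<r$,
\begin{align}
\Big(\sum_{j=1}^N\xi_s^{(j)}-N(r-s)\Big)_+\ &\preceq\ \xi_r\ \preceq\ \Big(\sum_{j=1}^N\xi_s^{(j)}-(r-s)\Big)_+,\label{limD}\\
\Big(\zeta_s+\sum_{j=2}^N\xi_s^{(j)}-(N-1)(r-s)\Big)_+\ &\preceq\ \zeta_r\ \preceq\ \zeta_s+\sum_{j=2}^N\xi_s^{(j)} .\label{limU}
\end{align}
Within each bound all variables are independent, the $\xi_s^{(j)}$ are copies of $\xi_s$, and $N$ is geometric with
$$
\P(N=1)=\frac{r^{-\kappa}+\lambda}{s^{-\kappa}+\lambda}=\exp\Big(-\int_s^ra\Big).
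$$
These inequalities also hold for any subsequential limit at an irrational $r$. They show that the Wasserstein distance between the laws at $s$ and $r$ is $O(r-s)$, locally uniformly. Letting rational $s$ increase to $r$, we see that the limits exist for all $r>0$ along the same subsequence. They are continuous in $r$ for the Wasserstein distance, and they satisfy (\ref{limD})--(\ref{limU}) for all $s<r$. By Lemma~\ref{L:mom}, the means converge, the $k$-th moments are locally bounded, and
\begin{equation}\label{limmom}
\E[\xi_r^k]+\E[\zeta_r^k]\leq Cr^k\qquad\mbox{for }r\leq1 .
\end{equation}
We set $m(r)=\E[\xi_r]$ and $g(r)=\int_0^ra(s)m(s)\dd s$. By (\ref{limmom}), $g(r)\leq Cr$ for $r\leq1$.
\medskip

{\it Step 2: the limiting equation.} Let $\pi_r$ be the law of $\xi_r$, and let $\xi_r'$ be an independent copy of $\xi_r$. For $y\geq0$ define
$$
\Theta_r(y)=\P(\xi_r>y),\qquad\Pi_r(y)=\E[(\xi_r-y)_+],\qquad\Gamma_r(y)=\E[(\xi_r+\xi_r'-y)_+]-\Pi_r(y).
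$$
Write $(\pi_r*f)(y)=\int_{[0,y]}f(y-z)\,\pi_r({\rm d}z)$. Distinguishing $\xi_r\leq y$ from $\xi_r>y$ gives
\begin{equation}\label{Gamma}
\Gamma_r=\pi_r*\Pi_r+m(r)\Theta_r,\qquad\partial_y^+\Gamma_r=-\pi_r*\Theta_r,\qquad\partial_y^+\Pi_r=-\Theta_r ,
\end{equation}
where $\partial_y^+$ is the right derivative.

Let $\eta=r-s$. Then $\P(N=1)=1-a(s)\eta+O(\eta^2)$, $\P(N=2)=a(s)\eta+O(\eta^2)$ and $\E[N;N\geq3]=O(\eta^2)$. The two bounds in (\ref{limD}) agree when $N=1$, and differ by at most $\eta$ when $N=2$. Therefore
\begin{equation}\label{expan}
\Pi_r(y)=\Pi_s(y+\eta)+a(s)\eta\,\Gamma_s(y+\eta)+O(\eta^2),
\end{equation}
uniformly in $y\geq0$ and locally uniformly in $s$. Since $\Gamma$ is jointly continuous, summing (\ref{expan}) over a fine partition gives
\begin{equation}\label{mildPi}
\Pi_r(y)=\Pi_s(y+r-s)+\int_s^ra(z)\,\Gamma_z(y+r-z)\dd z\qquad\mbox{for all }s<r .
\end{equation}
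Take right derivatives in $y$, using (\ref{Gamma}) and dominated convergence. We find that $f=\Theta$ solves the linear equation
\begin{equation}\label{lin}
f_r(y)=f_s(y+r-s)+\int_s^ra(z)\,(\pi_z*f_z)(y+r-z)\dd z\qquad(0<s<r,\ y\geq0).
\end{equation}

{\it Step 3: a Liouville theorem.} We now prove that
\begin{equation}\label{liou}
\Pi_r=g(r)\,\Theta_r\qquad\mbox{for all }r>0 .
\end{equation}
The point is that $w_r=\Pi_r-g(r)\Theta_r$ solves the same equation (\ref{lin}) as $\Theta$, but is negligible compared with $\Theta$ at small scales.

Consider the functions along a line $z\mapsto(z,c-z)$. By (\ref{Gamma}), (\ref{mildPi}) and (\ref{lin}), both $\Pi$ and $\Theta$ are absolutely continuous along it, with derivatives $a\,(\pi*\Pi+m\Theta)$ and $a\,\pi*\Theta$. Since $g'=am$, the derivative of $w$ is $a\,\pi*w$. So $w$ solves (\ref{lin}).

Fix $\eps>0$, and let $f$ be one of the two solutions $\pm w-\eps\Theta$. Its $L^1([0,\infty))$ norm is locally bounded in $r$. Take positive parts in (\ref{lin}) and integrate over $y$. Since $\pi_z$ is a probability measure and $a(z)\leq\kappa/z$, Gronwall's lemma gives
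\begin{equation}\label{gron}
\|(f_r)_+\|_1\leq(r/s)^\kappa\,\|(f_s)_+\|_1 .
\end{equation}
If $f=-w-\eps\Theta$, then $f_s\leq(g(s)-\eps)\Theta_s\leq0$ for small $s$. If $f=w-\eps\Theta$, then by the monotonicity of $\Theta_s$,
$$
f_s(y)\leq\Pi_s(y)-\eps\Theta_s(y)\leq\Pi_s(y+\eps).
$$
By (\ref{limmom}), this gives
$$
\|(f_s)_+\|_1\leq\tfrac12\E[(\xi_s-\eps)_+^2]\leq\eps^{2-k}\,\E[\xi_s^k]\leq C\eps^{2-k}s^k .
$$
As $k>\kappa$, letting $s\downarrow0$ in (\ref{gron}) shows in both cases that $f_r\leq0$ almost everywhere. Thus $|w_r|\leq\eps\Theta_r$ a.e., for every $\eps>0$. By right continuity, (\ref{liou}) follows.
\medskip

{\it Step 4: conclusion.} If $g(r)=0$, then (\ref{liou}) gives $\xi_r=0$. If $g(r)>0$, then (\ref{liou}) and (\ref{Gamma}) give
\begin{equation}\label{explaw}
\Pi_r(y)=m(r)e^{-y/g(r)},\qquad\P(\xi_r>y)=\frac{m(r)}{g(r)}\,e^{-y/g(r)} .
\end{equation}
If $m(s)=0$, then $m=0$ on $[s,\infty)$ by the upper bound in (\ref{limD}). If $m(s)>0$, then $\xi_s$ is unbounded by (\ref{explaw}), and the lower bound in (\ref{limD}) shows that $m>0$ on $[s,\infty)$. So either $m\equiv0$ or $m>0$ everywhere.

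In the second case, take $y=0$ in (\ref{expan}), and use (\ref{explaw}) and $\Gamma_s(0)=m(s)$. This shows that $m$ has right derivative $am-m/g$. Both $m$ and this right derivative are continuous, so $m$ is $C^1$, and (c) is proved.

It remains to identify $\zeta_r$. For $z>0$ let $\Lambda(r)=\E[e^{-z\zeta_r}]$. Expanding (\ref{limU}) as in Step 2 and using (\ref{explaw}), we get
$$
\Lambda'=a\,\big(\E[e^{-z\xi_r}]-1\big)\Lambda=-\frac{z\,am}{1+zg}\,\Lambda=-\frac{zg'}{1+zg}\,\Lambda .
$$
By (\ref{limmom}), $\Lambda(0+)=1$. Hence $\Lambda=1/(1+zg)$, so $\zeta_r$ is exponential with mean $g(r)$. This completes the proof of (b), and of Prop.~\ref{P:lim}.
\qed

\appendix

\section{Random walk estimates}\label{S:RW}

{\bf Proof of Lemma \ref{L:K}.} From the definition of $h$,
\begin{equation}\label{ultra}
h(v_1+\dots+v_n)\leq\max_ih(v_i)+d\log n .
\end{equation}
By (\ref{ass}), and since $p_1(w)\geq e^{-1}q(w)$ and $p_1(0)\geq e^{-1}$, there are $C_\eps, c_\eps>0$ such that for all $w\in\Z^d$,
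\begin{equation}\label{qbd}
q(w)\leq C_\eps e^{-(1-\eps)h(w)},\qquad p_1(w)\geq c_\eps e^{-(1+\eps)h(w)} .
\end{equation}
If $n\geq1$ jumps add up to $v$, then by (\ref{ultra}) one of them has height at least $h(v)-d\log n$. That jump is determined by $v$ and the others. Hence
$$
q^{*n}(v)\leq n\sup\{q(w):h(w)\geq h(v)-d\log n\}\leq C_\eps n^{d+1}e^{-(1-\eps)h(v)} .
$$
Average over the Poisson number of jumps, noting that $n=0$ contributes only to $v=0$. This gives $p_t(v)\leq C_\eps'(1+t)^{d+1}e^{-(1-\eps)h(v)}$, which implies (\ref{Kup}).

For (\ref{Klow}), let $t\geq1$, and let $v$ be a sum of $J$ vectors of height at most $H$. Consider the event that during $[0,t-1]$ the walk $X$ makes no jump higher than $x$ and at most $2t$ other jumps. The two conditions are independent, so by Markov's inequality the event has probability at least $\frac12e^{-tQ(x)}$. On this event, (\ref{ultra}) gives
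$$
h(v-X_{t-1})\leq\max\{x,H\}+d\log(2t+J).
$$
Since $p_t(v)=\E^X[p_1(v-X_{t-1})]$, the second bound in (\ref{qbd}) yields (\ref{Klow}).
\qed

\section{Proof of Lemma \ref{L:ode}}\label{S:ode}

{\bf Proof of (i).} Let $\lambda=0$, and let $(A,B)$ be a non-constant positive solution which is defined and bounded for $\tau\to-\infty$. Put $\phi=B-B_*$. Then (\ref{ode}) gives
$$
\dot A=(\kappa-1)\frac AB\,\phi,\qquad\ddot\phi+\dot\phi=\kappa\dot A ,
$$
and therefore
$$
\frac{{\rm d}}{{\rm d}\tau}\big(e^\tau\phi\dot\phi\big)=e^\tau\Big(\dot\phi^2+\kappa(\kappa-1)\frac AB\,\phi^2\Big)>0 .
$$
The inequality is strict because $\phi=\dot\phi=0$ holds only at the equilibrium. Both $\phi$ and $\dot\phi=\kappa A-B$ are bounded as $\tau\to-\infty$, so $e^\tau\phi\dot\phi\to0$ there. Hence $\phi\dot\phi>0$ at all times. It follows that $\phi$ has a constant sign, and that $\dot A$ and $\dot B$ have the same sign as $\phi$.

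In particular, $(A,B)$ has a limit as $\tau\to-\infty$. This limit lies in $(0,\infty)^2$. Indeed, if $\phi<0$, then $A$ and $B$ are decreasing, and if $\phi>0$, then $\kappa A>B>B_*$. The limit is thus the equilibrium $(A_*,B_*)$, and the solution lies on its unstable manifold.

By (\ref{jac}) the equilibrium is a hyperbolic saddle, and the eigenvector for $\omega$ has a non-zero first component. So near the saddle the unstable manifold is a smooth curve parametrized by $z=A-A_*$, on which $\dot z=\omega z+O(z^2)$. Up to shifts of $\tau$, it carries exactly two non-constant solutions $(A_\pm,B_\pm)$. We normalize them by
$$
A_\pm(\tau)=A_*\pm e^{\omega\tau}(1+o(1))\qquad\mbox{as }\tau\to-\infty .
$$
They exist and stay positive for all times, since $-1/B\leq\dot A/A\leq\kappa-1$ and $-B\leq\dot B\leq\kappa A$. By the first paragraph, $A_+$ and $B_+$ increase strictly, while $A_-$ and $B_-$ decrease strictly. Thus $\dot A/A=\kappa-1-1/B$ stays away from $0$ for $\tau\geq0$, and so $A_+\to\infty$ and $A_-\to0$ as $\tau\to\infty$. The function defined by
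$$
\Phi(\pm e^{\omega\tau})=A_\pm(\tau),\qquad\Phi(0)=A_*,\qquad\Phi(-\infty)=0
$$
has all the required properties.
\qed

\noindent{\bf Proof of (ii).} The difference $\Psi$ of two such solutions satisfies $\dot\Psi={\cal J}(\tau)\Psi$, where ${\cal J}(\tau)\to{\cal J}$ as $\tau\to-\infty$. By (\ref{omega}), $\kappa=\omega^2+\omega+1\geq3\omega$, so we can fix $\omega'\in(\omega,\kappa/2)$. Use the Euclidean norm in an eigenbasis of ${\cal J}$. If $\tau_1$ is sufficiently negative, then
$$
|\Psi(\tau_1)|\leq e^{\omega'(\tau_1-\tau_0)}|\Psi(\tau_0)|\qquad\mbox{for all }\tau_0<\tau_1 .
$$
Since $\Psi(\tau_0)=O(e^{\kappa\tau_0/2})$, letting $\tau_0\to-\infty$ gives $\Psi(\tau_1)=0$. So the two solutions coincide.
\qed

\end{document}
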